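\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}{Remarks}

\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{A sharp Zalcman inequality for large indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Schwarz Lemma has a quantitative form that measures how far a map is
from being extremal. We prove a result of the same kind for de Branges'
inequality $|a_n|\le n$, with a constant independent of $n$. We deduce that
Zalcman's conjecture $|a_n^2-a_{2n-1}|\le (n-1)^2$ holds on the whole class
of normalized univalent functions for all but finitely many $n$, and that
Ma's generalization of it holds whenever both indices exceed an absolute
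constant.
\end{abstract}

\maketitle

Let $\varphi$ be an analytic self-map of the unit disk that fixes the
origin, and put $a=|\varphi'(0)|$. Osserman \cite{O} used the refinement
\begin{equation}\label{oss}
|\varphi(z)|\le |z|\,\frac{|z|+a}{1+a|z|}
\end{equation}
of the Schwarz Lemma to show that the defect $1-a$ is felt all the way out
to the boundary. If $\varphi$ takes a point $b$ of the unit circle to the
circle and $\varphi'(b)$ exists, then $|\varphi'(b)|\ge 2/(1+a)$.

By composing such maps continuously, L\"owner \cite{L} generated the class
$\cS$ of univalent functions $f(z)=z+a_2z^2+\cdots$ in the disk. There the
counterpart of the Schwarz Lemma is de Branges' theorem \cite{dB}: the numbers
$$
\eps_n=1-|a_n|/n,\qquad n\ge2,
$$
are nonnegative, and vanish only for rotations of the Koebe function
$K(z)=z/(1-z)^2$. In the 1960s Zalcman conjectured the stronger inequality
$|a_n^2-a_{2n-1}|\le(n-1)^2$. We prove it for all large $n$ (Theorem 1).
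Upper bounds on the coefficients cannot suffice for this. When $|a_n|$ is
close to $n$, one must show that $a_{2n-1}$ is also nearly extremal, with an
error that is \emph{linear} in $\eps_n$ (Theorem 2), and that it points in
nearly the same direction as $a_n^2$.

\begin{theorem}[The Zalcman inequality]
There is an absolute constant $C_0$ with the following property. Suppose
that
\begin{itemize}
\item[(a)] $f\in\cS$,
\item[(b)] $2\le m\le n$,
\item[(c)] $\lambda\ge C_0(\log m)/m$.
\end{itemize}
Then
\begin{equation}\label{main}
|\lambda a_ma_n-a_{m+n-1}|\le \lambda mn-(m+n-1),
\end{equation}
with equality exactly for the rotations of $K$.
\end{theorem}

\begin{corollary}
There is an absolute constant $n_0$ such that for all $f\in\cS$ and all
$m,n\ge n_0$,
\begin{equation}\label{ma}
|a_ma_n-a_{m+n-1}|\le(m-1)(n-1).
\end{equation}
In particular, Zalcman's conjecture is true for every $n\ge n_0$.
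\end{corollary}

\begin{proof}
Condition (c) allows $\lambda=1$ once the smaller index is large.
\end{proof}

\begin{remarks}\leavevmode
\begin{itemize}
\item[1.]
Zalcman's inequality is classical for $n=2$. Brown and Tsao \cite{BT} proved
it for starlike and for typically real functions, and Ma \cite{M1} for
close-to-convex functions when $n\ge4$. Inequality \eqref{ma} was conjectured
for all $m,n\ge2$ by Ma \cite{M2}.
\item[2.]
Efraimidis and Vukoti\'c \cite{EV} derived an asymptotic form of \eqref{ma}
for each fixed $f$ from Hayman's regularity theorem. There the threshold
depends on $f$.
\item[3.]
Krushkal treated Zalcman's conjecture for $3\le n\le6$ in \cite{K1,K2}, and
has announced a proof for all $n$ by Teichm\"uller space methods; see
\cite{K3}. We have not verified those arguments and do not use them.
Theorem 1 goes beyond the conjecture in two ways: it has two indices, and
\eqref{main} becomes stronger as $\lambda$ decreases.
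\item[4.]
The order $(\log m)/m$ in (c) is best possible. The spirallike functions
$z(1-z)^{-1-e^{i\beta}}$ have
$$
\frac{a_j}{j}=\prod_{\nu=2}^j\Bigl(1+\frac{e^{i\beta}-1}{\nu}\Bigr).
$$
Put $h_j=\sum_{\nu=2}^j1/\nu$. As $\beta\to0$ we have
$\arg a_j=h_j\beta+O(\beta^2)$ and
$0\le\eps_j\le h_j\beta^2/2+o(\beta^2)$. Squaring \eqref{main} with $m=n$
and comparing the terms in $\beta^2$ gives
$$
\frac{\lambda n^2}{2n-1}-1\ge\frac{(2h_n-h_{2n-1})^2}{2h_n}.
$$
Thus $\lambda\ge(1+o(1))(\log n)/n$ is necessary.
\end{itemize}
\end{remarks}

\begin{theorem}[Stability in de Branges' theorem]
There is an absolute constant $C$ such that for all $f\in\cS$ and
$2\le m\le 2n$, $n\ge2$,
\begin{equation}\label{stab}
\eps_m\le C\eps_n\quad\mbox{if $n$ is even or $m$ is odd.}
\end{equation}
In the remaining case, $\eps_m\le C(\eps_n+\eps_2)$.
\end{theorem}

\begin{corollary}
Let $\alpha=\lim_{r\to1}(1-r)^2\max_{|z|=r}|f(z)|$ be the Hayman index of
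$f\in\cS$. Then $\eps_m\le C(1-\alpha)$ for every $m\ge2$.
\end{corollary}

\begin{proof}
Hayman's regularity theorem \cite[Ch.~5]{D} says that $|a_n|/n\to\alpha$.
Let $n\to\infty$ through even values in \eqref{stab}.
\end{proof}

\begin{remarks}\leavevmode
\begin{itemize}
\item[1.]
Corollary 2 is an analogue for $\cS$ of Osserman's boundary inequality. A
defect in any one coefficient forces a proportional defect in the growth at
the boundary.
\item[2.]
Comparisons between such defects near $K$, for fixed indices, go back to
Bombieri \cite{Bo}; see also Bshouty \cite{Bs}. The point of Theorem 2 is
that $C$ does not depend on the indices.
\item[3.]
The parity condition, which already appears in \cite{Bo}, cannot be dropped.
Let $b(t)=\beta$ for $t\le\beta^2$ and $b(t)=0$ afterwards. Driving L\"owner's
equation by equal masses at $-e^{\pm ib(t)}$ gives
$$
a_2=2\int_0^\infty e^{-t}\cos b\,dt,\qquad
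a_3=a_2^2-2\int_0^\infty e^{-2t}\cos2b\,dt.
$$
Then $\eps_2\sim\beta^4/2$, while $\eps_3=O(\beta^6)$.
\end{itemize}
\end{remarks}

From now on $C$, and the constants implied by $\lesssim$, $\asymp$ and
$O(\cdot)$, are absolute. We use four classical results.

\medskip
(A) \emph{L\"owner's equation} \cite{L}, \cite[Ch.~3]{D}. For a dense set of
$f\in\cS$ there are functions $f_t$, $t\ge0$, with $f_0=f$ and
$e^{-t}f_t\in\cS$, and a continuous $\kappa(t)$ of modulus one, such that
$$
\frac{\partial f_t}{\partial t}=zf_t'(z)\,\frac{1+\kappa z}{1-\kappa z}.
$$
It suffices to prove our inequalities for these $f$. Write
$$
\log\frac{f_t(z)}{e^tz}=2\sum_{k\ge1}\frac{c_k(t)}{k}z^k,
$$
so that $c_k=1$ for the Koebe function. Comparing coefficients gives
\begin{equation}\label{S}
c_k'=kS_k,\qquad S_k=c_k+2\sum_{0<j<k}c_j\kappa^{k-j}+\kappa^k .
\end{equation}

(B) \emph{De Branges' identity} \cite{dB}, in the form given in \cite{FP}.
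Let $y=e^{-t}$, and in terms of Jacobi polynomials let
\begin{equation}\label{Lam}
\Lambda_k^n(t)=y^k\sum_{j=k}^{n-1}P_{j-k}^{(2k,0)}(1-2y),\qquad
u_n(t)=\frac1n\sum_{k\ge1}\Lambda_k^n(t)|S_k(t)|^2 .
\end{equation}
Empty sums are zero. Then $\Lambda_k^n\ge0$, and
\begin{equation}\label{dB}
\Delta_n:=\sum_{k=1}^{n-1}\Bigl(1-\frac kn\Bigr)\frac{1-|c_k(0)|^2}{k}
=\int_0^\infty u_n\,dt .
\end{equation}

(C) \emph{The second Lebedev--Milin inequality} \cite[Ch.~5]{D}, applied to
$(f(z)/z)^{1/2}$, gives $|a_n|\le ne^{-\Delta_n}$. Hence
$\Delta_n\le2\eps_n$ whenever $\eps_n\le1/2$.

\smallskip
(D) \emph{Baernstein's theorem} \cite{Ba}. If $f\in\cS$, $0<r<1$, and $\Psi$
is convex and nondecreasing, then
$$
\int_{-\pi}^\pi\Psi(\log|f(re^{i\theta})|)\,d\theta\le
\int_{-\pi}^\pi\Psi(\log|K(re^{i\theta})|)\,d\theta .
$$

We also need two known descriptions of the weights $\Lambda_k^n$; see
Weinstein \cite{We} and Wilf \cite{Wi}. The generating function of the Jacobi
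polynomials \cite[\S6.4]{AAR} gives, for $0<r<1$,
\begin{equation}\label{gen}
\sum_{n\ge1}\Lambda_k^nr^n=K(r)\,\frac{1-w}{1+w}\,w^k,
\quad\mbox{where $K(w)=yK(r)$, $0<w<1$.}
\end{equation}
Multiplying by $e^{\pm ik\theta}$ and summing over $k$, we get
\begin{equation}\label{cheb}
\sum_{k\in\mathbb Z}\Lambda_{|k|}^ne^{ik\theta}=U_{n-1}(x),
\qquad x=1-y(1-\cos\theta),
\end{equation}
where $U_{n-1}(\cos\phi)=\sin n\phi/\sin\phi$. De Branges needed only the
sign of the weights. The next two lemmas give their size.

\begin{lemma}[The weights from below]\label{lower}
There is an absolute constant $0<\gamma\le1/2$ such that, with $n\ge2$,
$N=ne^{-t/2}$ and $\omega=\min(1,n^2t)$,
$$
\frac1n\Lambda_k^n(t)\gtrsim\omega\min(N^2,1/N)
\quad\mbox{for $1\le k\le\max(1,\gamma N)$.}
$$
\end{lemma}

\begin{proof}
Since $\Lambda_1^2=y$, we may assume $n\ge3$. With $x$ as in \eqref{cheb},
write
$\langle g\rangle=\frac1{2\pi}\int_{-\pi}^\pi g(x)\cos k\theta\,d\theta$.
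By Legendre's addition theorem, $\langle P_j\rangle\ge0$ for every Legendre
polynomial $P_j$. Gegenbauer's connection formula \cite[\S7.1]{AAR} reads
$$
U_{n-1}=\sum_{0\le2\nu\le n-1}
\frac{(n-1-\nu)!}{(3/2)_{n-1-\nu}}\cdot\frac{(1/2)_\nu}{\nu!}\,(2j+1)P_j,
\qquad j=n-1-2\nu,
$$
and each of the two fractions is $\gtrsim n^{-1/2}$.

We compare $U_{n-1}$ with a monotone kernel. Let
$$
\Pi_r(x)=\sum_{j\ge0}(2j+1)r^jP_j(x)=\frac{1-r^2}{(1-2rx+r^2)^{3/2}},
$$
and put $\Phi=\Pi_{r^2}-r^n\Pi_r$ with $r=2^{-24/n}$. The coefficient of
$(2j+1)P_j$ in $\Phi$ is $r^{2j}-r^{n+j}$. It is always at most $1$, and it is
at most $0$ for $j\ge n$. Therefore
$$
n\Lambda_k^n\gtrsim\langle\Phi(x)+(-1)^{n-1}\Phi(-x)\rangle .
$$
The substitution $\theta\mapsto\theta+\pi$ turns $-x$ into $x-d$, where
$d=2(1-y)$. Making it in the second term and integrating by parts, we obtain
\begin{equation}\label{parts}
n\Lambda_k^n\gtrsim y\int_{-\pi}^\pi
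G\,\sin\theta\,\frac{\sin k\theta}{k}\,d\theta,
\qquad G=\Phi'(x)\pm\Phi'(x-d),
\end{equation}
the sign being that of $(-1)^{n-1+k}$.

On $[-1,1]$ we have $1-2r^2x+r^4\le4(1-2rx+r^2)$. So for $\nu=1,2$,
$$
r^n\Pi_r^{(\nu)}\le128\,r^{n-2}\,\Pi_{r^2}^{(\nu)}\le\tfrac12\Pi_{r^2}^{(\nu)},
$$
and consequently
$\Phi^{(\nu)}(x)\asymp n^{2+2\nu}\bigl(1+n^2(1-x)\bigr)^{-3/2-\nu}$.
Let $\omega'=1$ for the plus sign in \eqref{parts}, and
$\omega'=\min(1,n^2d)$ for the minus sign. In both cases
$\omega'\gtrsim\omega$. Since $n^2(1-x)\asymp N^2\theta^2$,
$$
0\le G\lesssim\omega'n^4(1+N|\theta|)^{-5},\qquad
G\gtrsim\omega'n^4\ \mbox{ when $N|\theta|\le1$.}
$$
Hence $\int G\sin^2\theta\,d\theta\gtrsim\omega'n^4\min(1,N^{-3})$, which
proves the lemma for $k=1$. For $k\ge2$, the integral in \eqref{parts}
differs from this one by at most
$$
k\int_{-\pi}^\pi G\,|\theta|^3\,d\theta\lesssim\omega'n^4kN^{-4}.
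$$
That is less than half the main term if $k\le\gamma N$ and $\gamma$ is small.
\end{proof}

\begin{lemma}[The weights from above]\label{upper}
Let $m\ge2$, and define $w=w(t)\in(0,1)$ by $K(w)=m(m-1)e^{-t}$. Then
$$
\frac1m\Lambda_k^m(t)\lesssim\frac{1-w}{1+w}\,w^k\quad\mbox{for all $k\ge1$.}
$$
\end{lemma}

\begin{proof}
Put $b=e^{-t/2}$ and $N=mb$. Suppose first that $k\ge2N$. By Jacobi's
differential equation, the term $g(y)=y^kP_{j-k}^{(2k,0)}(1-2y)$ of
\eqref{Lam} satisfies
$$
\bigl(y(1-y)g'\bigr)'=\bigl(k^2/y-j(j+1)\bigr)g .
$$
It is positive and increasing for small $y>0$, so it stays nonnegative as
long as $j(j+1)y\le k^2$. Hence
$\Lambda_k^m\le\Lambda_k^{m+1}\le\dots\le\Lambda_k^{2m}$. The claim now
follows from \eqref{gen} with $r=1-1/m$, because $K(r)=m(m-1)$ and
$r^{2m}\ge1/16$.

If $1\le k<2N$, then $1-w\asymp1/N$ and $w^k\asymp1$, so we must show that
$b\Lambda_k^m\lesssim1$. Define $\phi(\theta)\in[0,\pi]$ by
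$\sin(\phi/2)=b\sin(\theta/2)$. By \eqref{cheb},
$$
b\Lambda_k^m\le b(\Lambda_k^m+\Lambda_k^{m+1})
=\frac1\pi\int_0^\pi
\frac{\sin\bigl((m+\frac12)\phi\bigr)\cos k\theta}{\sin(\theta/2)}\,d\theta .
$$
It is thus enough to bound $\int_0^1\theta^{-1}\sin\psi\,d\theta$ for the two
phases $\psi=(m+\frac12)\phi\pm k\theta$. We have
$$
\phi''=-\frac{b(1-b^2)\sin(\theta/2)}{2\bigl(1-b^2\sin^2(\theta/2)\bigr)^{3/2}},
$$
so $|\psi''|\asymp q\theta$ on $[0,1]$, where $q=mb(1-b^2)$. Let
$\theta_0=\min(1,q^{-1/3})$. On $[0,\theta_0]$ we may replace $\psi$ by
$\psi'(0)\theta$ with a bounded error in the integral, which then becomes a
bounded sine integral. By van der Corput's second derivative test, an
interval $[\theta_1,2\theta_1]\cap[0,1]$ with $\theta_1\ge\theta_0$
contributes $O((q\theta_1^3)^{-1/2})$. These contributions have a bounded
sum over $\theta_1=2^j\theta_0<1$.
\end{proof}

\begin{lemma}[The growth defect]\label{defect}
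Let $s\ge0$, $0<\rho<1$ and $|\eta|=1$, and put
\begin{equation}\label{delta}
\delta=\log\frac{e^sK(\rho)}{|f_s(\rho\bar\eta)|},\qquad
e_k=c_k(s)\bar\eta^k-1 .
\end{equation}
Then
\begin{itemize}
\item[(i)] $\sum_{k\ge1}\rho^k|e_k|^2/k\le\delta$,
\item[(ii)] $\int_s^\infty u_m\,dt\lesssim\delta$ if $m\ge2$ and
$m^2e^{-s}\le K(\rho)$,
\item[(iii)] $\delta\le12\,|\re e_1|$ if $\rho=1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\delta=-2\sum\rho^k\re e_k/k$ and
\begin{equation}\label{polar}
-2\re e_k=|e_k|^2+1-|c_k(s)|^2 .
\end{equation}
Apply \eqref{dB} to $e^{-s}f_s$, multiply by $n\rho^n$, and sum over $n$
using \eqref{gen}. Together with \eqref{polar}, this gives
\begin{equation}\label{abel}
\delta=\sum_{k\ge1}\rho^k\frac{|e_k|^2}{k}
+\int_s^\infty\frac{1-w}{1+w}\sum_{k\ge1}w^k|S_k|^2\,dt,
\end{equation}
where $K(w)=e^{s-t}K(\rho)$. This proves (i).

The distortion estimate $|zf_s'/f_s|\le(1+|z|)/(1-|z|)$ shows that $\delta$
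is a nondecreasing function of $\rho$. So in (ii) we may decrease $\rho$
until $K(\rho)=m(m-1)e^{-s}$, and then combine \eqref{abel} with
Lemma \ref{upper}.

For (iii), apply (D) to $F(z)=\eta e^{-s}f_s(\bar\eta z)$, taking
$\Psi(\xi)=(\xi-\log|K(re^{i\phi})|)^+$ with $0\le\phi\le\pi$. Since
$|K(re^{i\theta})|$ decreases with $|\theta|$, we obtain
$$
0\ge\int_{-\phi}^\phi\log\Bigl|\frac{F}{K}(re^{i\theta})\Bigr|\,d\theta
=4\sum_{j\ge1}\frac{\re e_j}{j^2}\,r^j\sin j\phi .
$$
Multiply by $k\sin\phi\pm\sin k\phi\ge0$, integrate over $[0,\pi]$, and let
$r\to1$. The result is $|\re e_k|\le k^3|\re e_1|$. Since
$\sum k^22^{-k}=6$, (iii) follows.
\end{proof}

\begin{remarks}\leavevmode
\begin{itemize}
\item[1.]
Part (i) is a finite-radius form of Bazilevich's theorem \cite[Ch.~5]{D}.
For Abel means of de Branges' inequalities, see Andreev and Duren \cite{AD}.
The last step in (iii) is the classical coefficient estimate for typically
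real functions.
\item[2.]
Below we follow $\delta$ along a trajectory of L\"owner's flow. Applied to
the maps $f_{t+h}^{-1}\circ f_t$, with $h\to0$, inequality \eqref{oss} says
exactly that $\delta'\le0$. Thus $\delta$ adds up the losses in \eqref{oss}
along the trajectory.
\end{itemize}
\end{remarks}

To pass from the numbers $c_k$ back to $a_m$ we use the following notation.
For a sequence $e=(e_k)$ and a power series $g=\sum g_kz^k$, let
$$
\|e\|_m^2=\sum_{k=1}^{m-1}\frac{|e_k|^2}{k},\qquad
E(z)=2\sum_{k=1}^{m-1}\frac{e_k}{k}z^k,\qquad
L_m(g)=\sum_{k=0}^{m-1}\Bigl(1-\frac km\Bigr)g_k .
$$
Thus $mL_m(g)$ is the coefficient of $z^{m-1}$ in $g(z)/(1-z)^2$. Put
$\mu_m=L_m(E)$. For a second sequence $\tilde e$, put
$$
B_m(e,\tilde e)=L_m\bigl((E-\mu_m)(\tilde E-\tilde\mu_m)\bigr).
$$

\begin{lemma}[Exponentiation]\label{expo}
For $m\ge2$ one has $|B_m(e,\tilde e)|\lesssim\|e\|_m\|\tilde e\|_m$. If
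$e_k=c_k(0)-1$ and $\|e\|_m$ is less than a small absolute constant, then,
for a suitable branch of the logarithm,
\begin{equation}\label{log}
\log\frac{a_m}{m}=\mu_m+\frac12B_m(e,e)+O(\|e\|_m^3).
\end{equation}
Moreover,
\begin{equation}\label{remu}
-\re\mu_m=\Delta_m+\sum_{k=1}^{m-1}\Bigl(1-\frac km\Bigr)\frac{|e_k|^2}{k}.
\end{equation}
\end{lemma}

\begin{proof}
Let $z=(1-1/m)e^{i\theta}$ and $l(\theta)=\log(2+m|\theta|)$. By Cauchy's
formula,
$$
|L_m(g)|\lesssim\int_{-\pi}^\pi|g(z)|\,\frac{m\,d\theta}{(1+m|\theta|)^2}.
$$
Since $|z^k-1|\le\min(2,k|1-z|)$,
$$
|E(z)-\mu_m|^2\le4\|e\|_m^2\sum_{k=1}^{m-1}\frac{|z^k-1+k/m|^2}{k}
\lesssim\|e\|_m^2\,l(\theta).
$$
The functions $l$ and $l^{3/2}\exp(C\sqrt l\,)$ have uniformly bounded
integrals against the above measure. This gives the bound on $B_m$, and also
$$
L_m\bigl(\exp(E-\mu_m)\bigr)=1+\tfrac12B_m(e,e)+O(\|e\|_m^3).
$$
As $a_m/m=L_m(\exp E)$, we get \eqref{log}. Finally, \eqref{remu} follows
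from \eqref{polar}.
\end{proof}

Both theorems rest on the next lemma.

\begin{lemma}[The Stability Lemma]\label{key}
There is an absolute constant $0<\eps_*\le1/2$ with the following property.
Let $n\ge2$ and $\eps_n\le\eps\le\eps_*$. Then
\begin{itemize}
\item[(i)] after a rotation of $f$, the sequence $e_k=c_k(0)-1$ satisfies
$\|e\|_{2n}^2\lesssim\eps$,
\item[(ii)] $\Delta_m\lesssim\eps$ for $2\le m\le2n$, provided that $m$ is
odd, or $n$ is even, or $\eps_2\le\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
By (B) and (C), $\int_0^\infty u_n\,dt\le2\eps$. Let $N$ and $\omega$ be as
in Lemma \ref{lower}. We find a point of small growth defect at a late time
and follow it backwards. Since $\omega$ vanishes at $t=0$, the times
$t\lesssim n^{-2}$ need a separate argument.

\smallskip
\emph{Step 1. The trajectory.}
Let $T=\log(2n^2)$. Identity \eqref{dB} with index $2$, applied to
$e^{-T}f_T$, and Lemma \ref{lower} with $k=1$ give
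$$
1-|c_1(T)|^2=\int_T^\infty e^{T-t}|S_1|^2\,dt
\lesssim\int_T^\infty u_n\,dt\lesssim\eps .
$$
Choose $\eta(T)$ of modulus one with $c_1(T)\bar\eta(T)\ge0$. For $t\le T$,
let $z(t)=\rho(t)\bar\eta(t)$, with $|\eta(t)|=1$, solve
$$
z'=-zp,\qquad p=\frac{1+\kappa z}{1-\kappa z},\qquad z(T)=\bar\eta(T)/2 .
$$
Then $f_t(z(t))$ is constant. Define $\delta(t)$ and $e_k(t)$ by
\eqref{delta} at the point $z(t)$, and put $\zeta=\kappa\bar\eta$. By
Lemma \ref{defect}(iii), $\delta(T)\lesssim\eps$. Differentiating, we find
\begin{equation}\label{flow}
\eta'=i\eta\im p,\qquad
-\delta'=\frac{1+\rho}{1-\rho}\re p-1
=\frac{\rho\,|1+\zeta|^2}{|1-\zeta\rho|^2}.
\end{equation}
Also $K(\rho)=4N^2\exp(\delta(t)-\delta(T))$. As long as $\delta\le1$,
therefore,
\begin{equation}\label{radius}
4N^2\le K(\rho)\le11N^2,\qquad\rho\ge1/2,\qquad1-\rho\asymp1/N .
\end{equation}
In particular, the solution can be continued backwards as long as
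$\delta\le1$. In that range \eqref{flow} and Lemma \ref{defect}(i) give
\begin{equation}\label{basic}
-\delta'\asymp\frac{|1+\zeta|^2}{(|1-\zeta|+1/N)^2},\qquad
\sum_{k\le4N}\frac{|e_k|^2}{k}\lesssim\delta .
\end{equation}

\emph{Step 2. The defect stays small.}
Put $\tilde S_k=\bar\eta^kS_k$ and $\tilde S_0=e_0=0$. By \eqref{S},
$$
\tilde S_{k+1}-\zeta\tilde S_k=1+\zeta+e_{k+1}+\zeta e_k,\qquad k\ge0 .
$$
Let $J=\max(1,\lfloor\gamma N\rfloor)$. Since $N^2\ge1/2$, we have
$J\asymp N$ and $J\le4N$. Multiply the last identity by $b_k=1-k/J$ and sum
over $0\le k<J$:
$$
\frac{J+1}{2}(1+\zeta)=\sum_{k=1}^J(b_{k-1}-\zeta b_k)\tilde S_k
-\sum_{k=1}^J(b_{k-1}+\zeta b_k)e_k .
$$
Here $|b_{k-1}\pm\zeta b_k|\le|1\pm\zeta|+1/J$. Write
$Y^2=J^{-1}\sum_{k=1}^J|S_k|^2$. The Cauchy--Schwarz inequality and
\eqref{basic} give
$$
\tfrac12|1+\zeta|\le(|1-\zeta|+1/J)Y+C(|1+\zeta|+1/J)\sqrt\delta .
$$
Choose $\delta_0\in(0,1]$ with $C\sqrt{\delta_0}\le1/8$. If
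$\delta\le\delta_0$, then
$$
|1+\zeta|\le4(|1-\zeta|+1/J)Y+4C\sqrt\delta/J .
$$
When $|1+\zeta|\ge1$, the last term can be absorbed on the left. Otherwise
$|1-\zeta|\ge1$. In both cases \eqref{basic} yields
$-\delta'\lesssim Y^2+\delta/N^2$. By Lemma \ref{lower},
$\omega Y^2\lesssim u_n$. So, as long as $\delta\le\delta_0$,
\begin{equation}\label{gron}
-\delta'\le C_1\Bigl(\frac{u_n}{\omega}+\frac{\delta}{N^2}\Bigr),
\qquad-\delta'\le C_1n^2,
\end{equation}
where $C_1$ is absolute and the second bound comes directly from
\eqref{basic}.

Fix $\tau\in(0,1]$ with $C_1\tau\le\delta_0/3$, and let $t_0=\tau/n^2$. On
$[t_0,T]$ we have $\omega\ge\tau$, and $\int_0^TN^{-2}dt\le2$. Gronwall's
inequality gives $\delta\le C\eps$ there, which is at most $\delta_0/3$ if
$\eps_*$ is small. On $[0,t_0]$ the second bound in \eqref{gron} then gives
$\delta\le2\delta_0/3$. By continuity, the trajectory reaches $t=0$, and
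\eqref{radius}--\eqref{gron} hold throughout. Integrating by parts,
\begin{align*}
n^2\int_0^{t_0}\delta\,dt&=\tau\delta(t_0)-\int_0^{t_0}\omega\delta'\,dt\\
&\le\tau\delta(t_0)+2C_1\eps+\frac13\int_0^{t_0}\delta\,dt .
\end{align*}
We have shown that
\begin{equation}\label{step2}
\delta(t_0)+n^2\int_0^{t_0}\delta\,dt\lesssim\eps .
\end{equation}

\emph{Step 3. The interval $0\le t\le t_0$.}
Here $y\asymp1$ and $2n\le4N$. Write $\zeta=e^{i\theta}$ and
$v=\cot(\theta/2)$. At $\zeta=1$, the formulas below are understood by
continuity. If all the $e_j$ were zero, $\tilde S_k$ would equal
$$
\sigma_k=1+2\sum_{0<j<k}\zeta^j+\zeta^k=iv(1-\zeta^k).
$$
In general, by \eqref{S} and \eqref{basic},
\begin{equation}\label{model}
|\tilde S_k-\sigma_k|\le2\sum_{j\le k}|e_j|\lesssim n\sqrt\delta,
\qquad k\le2n .
\end{equation}
By \eqref{cheb}, $\sum_{k\ge1}\Lambda_k^m\le m$ and
$$
H_m:=\frac1m\sum_{k\ge1}\Lambda_k^m|\sigma_k|^2
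=v^2\Bigl(1-\frac{U_{m-1}(x)}{m}\Bigr).
$$
Thus $|\sqrt{u_m}-\sqrt{H_m}|\lesssim n\sqrt\delta$, and \eqref{step2} gives
\begin{equation}\label{equiv}
\eps+\int_0^{t_0}u_m\,dt\asymp\eps+\int_0^{t_0}H_m\,dt,\qquad2\le m\le2n .
\end{equation}
In particular, $\int_0^{t_0}H_n\,dt\lesssim\eps$.

The size of $H_m$ is elementary:
\begin{equation}\label{H}
H_m\asymp
\begin{cases}
v^2\min\bigl(1,m^2(1-x)\bigr),&\text{$m$ even},\\
v^2\min\bigl(1,m^2(1-x^2)\bigr),&\text{$m$ odd}.
\end{cases}
\end{equation}
Indeed, let $x=\cos\phi$ with $0\le\phi\le\pi/2$. Then $U_{m-1}(x)/m$ is the
mean of $\cos j\phi$ over $j=1-m,3-m,\dots,m-1$. If $m\phi\le\pi$, this mean
is nonnegative and falls short of $1$ by an amount $\asymp m^2\phi^2$. If
$m\phi\ge\pi$, its modulus is at most $1/(m\sin\phi)\le1/2$. The case $x<0$
follows from the parity of $U_{m-1}$.

If $m\le2n$ is odd, then $H_m\lesssim H_n$ by \eqref{H}, so that
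$\int_0^{t_0}u_m\,dt\lesssim\eps$ by \eqref{equiv}. Also
$\int_{t_0}^\infty u_m\,dt\lesssim\delta(t_0)\lesssim\eps$, by
Lemma \ref{defect}(ii) and \eqref{radius}. This proves (ii) for odd $m$.

Next, \eqref{basic} says that $-\delta'\asymp v^2\min(1,n^2(1-x))$. By
\eqref{H}, this is $\lesssim H_n$ for even $n$, and $\lesssim H_n+H_2$ for
every $n$. If $\eps_2\le\eps$, then $\int_0^{t_0}H_2\,dt\lesssim\eps$ by (C)
and \eqref{equiv}. So if $n$ is even or $\eps_2\le\eps$, we get
$\delta(0)\lesssim\eps$. Both (i) and (ii) then follow from
Lemma \ref{defect} with $s=0$.

\smallskip
\emph{Step 4. Assertion \textup{(i)} for odd $n$.}
Now $\delta(0)$ need not be $O(\eps)$. We show that the motion of the $c_k$
on $[0,t_0]$ is controlled apart from one real parameter $A$, and we then
bound $A$ by Lemma \ref{expo}.

Rotate so that $\eta(t_0)=1$. Since $1-x^2\ge y^2\sin^2\theta$ and
$\sin\theta=2v/(1+v^2)$, estimate \eqref{H} gives
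$$
\sqrt{H_n}\gtrsim\min(nv^2,|v|,n).
$$
Let $v_0=v$ when $|v|\le1/n$, and $v_0=0$ otherwise. Because
$|\zeta^k-(-1)^k|\le2k|v|$ and $|\sigma_k|\le2\min(|v|,k)$, we have
\begin{equation}\label{alt}
\sigma_k=i\bigl(1-(-1)^k\bigr)v_0+O\bigl(\sqrt{H_n}\bigr),\qquad k\le2n .
\end{equation}
Put
$$
A=\int_0^{t_0}v_0\,dt,\qquad V=\int_0^{t_0}\min(|v|,n)\,dt .
$$
We have $\min(|v|,n)\lesssim H_n^{1/2}+(H_n/n^2)^{1/4}$. H\"older's
inequality, with \eqref{step2} and $\int_0^{t_0}H_n\,dt\lesssim\eps$, gives
\begin{equation}\label{holder}
\int_0^{t_0}\bigl(\sqrt{H_n}+n\sqrt\delta\bigr)dt\lesssim\frac{\sqrt\eps}{n},
\qquad n|A|\le nV\lesssim\eps^{1/4}.
\end{equation}
Furthermore
$$
|\im p|=\frac{2\rho|\sin\theta|}{(1-\rho)^2+\rho|1-\zeta|^2}
\lesssim\min(|v|,n),
$$
so $|\eta-1|\lesssim V$ by \eqref{flow}. With \eqref{model}, this shows that
for $k\le2n$,
$$
S_k=\eta^k\tilde S_k
=\sigma_k+O\bigl(n\sqrt\delta\bigr)+O\bigl(nV\min(|v|,n)\bigr).
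$$
Integrating $c_k'=kS_k$, and using \eqref{alt} and \eqref{holder}, we find
$$
c_k(0)=c_k(t_0)-ik\bigl(1-(-1)^k\bigr)A+O(k\sqrt\eps/n).
$$
Now rotate $f$ once more, so as to multiply $c_k(0)$ by $\exp(ikA)$. Note
that $k^2A^2\lesssim k\sqrt\eps/n$, and that
$\sum_{k\le2n}|c_k(t_0)-1|^2/k\lesssim\eps$ before this rotation, by
\eqref{basic} and \eqref{step2}. For the rotated function, the sequence
$e_k=c_k(0)-1$ therefore splits as
\begin{equation}\label{split}
e=e^*+e^\circ,\qquad e_k^*=ik(-1)^kA,\qquad
\|e^\circ\|_{2n}^2\lesssim\eps .
\end{equation}

Let $X=n|A|$, so that $\|e^*\|_{2n}\lesssim X\lesssim\eps^{1/4}$. Modulo
$z^n$, the polynomial associated with $e^*$ is $iA(g-1)$, where
$g=(1-z)/(1+z)$. As $n$ is odd, $L_n(g^2)=1$ and $L_n(g)=1/n$. Hence
$$
B_n(e^*,e^*)=-A^2(1-n^{-2})\le0,
$$
while
$$
\sum_{k=1}^{n-1}\Bigl(1-\frac kn\Bigr)\frac{|e_k^*|^2}{k}
=\frac{n^2-1}{6}A^2\ge\frac{X^2}{7}.
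$$
Apply Lemma \ref{expo} with $m=n$, using $\Delta_n\ge0$ and
$|e_k|^2\ge\frac12|e_k^*|^2-|e_k^\circ|^2$. We obtain
$$
2\eps\ge\log\frac{n}{|a_n|}\ge\frac{X^2}{14}-C\bigl(\eps+X\sqrt\eps+X^3\bigr).
$$
If $\eps_*$ is small, the cubic term is absorbed, and $X^2\lesssim\eps$
follows. By \eqref{split}, this proves (i).
\end{proof}

We take $\eps_*$ so small that Lemma \ref{expo} applies to the sequence in
Lemma \ref{key}(i).

\begin{proof}[Proof of Theorem 2]
Let $\eps=\eps_n$ if $n$ is even or $m$ is odd, and let
$\eps=\eps_n+\eps_2$ otherwise. Since $\eps_m\le1$, we may assume that
$\eps\le\eps_*$. Then Lemmas \ref{expo} and \ref{key} give
$$
\eps_m\le\log\frac{m}{|a_m|}\le\Delta_m+C\|e\|_m^2\lesssim\eps .
$$
The inequality extends to all of $\cS$ by density.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Let $\ell=m+n-1\le2n$. Write
$$
\frac{a_ma_n}{mn}=(1-d)\xi,\qquad\frac{a_\ell}{\ell}=R\xi,
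$$
where $0\le d\le1$ and $|\xi|=1$. By de Branges' theorem, $|R|\le1$ and
$d\ge\max(\eps_m,\eps_n)$. We claim that
\begin{equation}\label{claim}
1-\re R\le C_2\,d\log m
\end{equation}
with $C_2$ absolute.

Put $\eps=Cd$, where $C\ge1$ is the constant of Theorem 2. If
$\eps>\eps_*$, then \eqref{claim} is trivial, so suppose that
$\eps\le\eps_*$. If $m$ is even, then $\eps_2\le C\eps_m\le\eps$. If $m$ is
odd, then either $n$ is even or $\ell$ is odd. Thus Lemma \ref{key}(ii)
applies to the index $\ell$ in every case, and as in the preceding proof,
$1-|R|\lesssim\eps$.

Rotations do not change $d$ or $R$, so we may assume that
$\|e\|_{2n}^2\lesssim\eps$. By \eqref{log},
$$
\arg R=\im(\mu_\ell-\mu_n-\mu_m)+O(\eps).
$$
The weights of $e_k/k$ in $\mu_\ell$ and in $\mu_n$ differ by at most $2k/n$.
The Cauchy--Schwarz inequality therefore gives
$$
|\mu_\ell-\mu_n|^2\lesssim\eps,\qquad|\mu_m|^2\lesssim\eps\log m .
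$$
Since $1-\re R\le1-|R|+\frac12(\arg R)^2$, this proves \eqref{claim}.

Now let $M=\lambda mn/\ell$, so that $M\ge\lambda m/2$. Inequality
\eqref{main} says that $|M(1-d)-R|\le M-1$. From $|R|\le1$ and
\eqref{claim},
\begin{align*}
|M(1-d)-R|^2&\le\bigl(M(1-d)-1\bigr)^2+2M(1-\re R)\\
&\le(M-1)^2-Md\,(M-2-2C_2\log m).
\end{align*}
If $C_0$ is large, then (c) makes the last parenthesis positive. This proves
\eqref{main} on a dense subset of $\cS$, and hence on $\cS$.

Finally, double $C_0$. Then \eqref{main} is the sum of the same inequality
for $\lambda/2$ and the inequality
$\frac\lambda2|a_ma_n|\le\frac\lambda2mn$. Equality therefore forces
$|a_n|=n$, so that $f$ is a rotation of $K$. Conversely, these rotations give
equality.
\end{proof}

\begin{remarks}[Concluding Remarks]\leavevmode
\begin{itemize}
\item[1.]
The proof leaves the finitely many cases $n<n_0$ of Zalcman's conjecture
unsettled. No compactness argument is used, so $n_0$ can in principle be
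computed, but we have not computed it, and our constants would make it very
large. Likewise, we prove nothing about \eqref{ma} when the smaller index is
below $n_0$.
\item[2.]
The logarithm in Theorem 1 enters only through $\mu_m$, that is, through the
arguments of the coefficients. Theorem 2, which concerns their moduli, has no
such loss. The spirallike examples following Corollary 1 show that this drift
in the argument really occurs.
\item[3.]
The use of Legendre's addition theorem to see the positivity of the weights
is due to Weinstein \cite{We}. Lemma \ref{lower} is a quantitative form of
that positivity. It is what allows the remainder in de Branges' identity,
which the proof of $|a_n|\le n$ discards, to control the losses in the
Schwarz inequality \eqref{oss}.
\end{itemize}
\end{remarks}

\begin{thebibliography}{AAR}

\bibitem[AAR]{AAR} Andrews, G.E., Askey, R. and Roy, R. {\em Special
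Functions}, Cambridge University Press 1999.

\bibitem[AD]{AD} Andreev, V.V. and Duren, P.L. ``Inequalities for logarithmic
coefficients of univalent functions and their derivatives.'' {\em Indiana
Univ. Math. J.} {\bf 37} (1988) 721--733.

\bibitem[Ba]{Ba} Baernstein, A. ``Integral means, univalent functions and
circular symmetrization.'' {\em Acta Math.} {\bf 133} (1974) 139--169.

\bibitem[Bo]{Bo} Bombieri, E. ``On the local maximum property of the Koebe
function.'' {\em Invent. Math.} {\bf 4} (1967) 26--67.

\bibitem[Bs]{Bs} Bshouty, D. ``A coefficient problem of Bombieri concerning
univalent functions.'' {\em Proc. Amer. Math. Soc.} {\bf 91} (1984) 383--388.

\bibitem[BT]{BT} Brown, J.E. and Tsao, A. ``On the Zalcman conjecture for
starlike and typically real functions.'' {\em Math. Z.} {\bf 191} (1986)
467--474.

\bibitem[dB]{dB} de Branges, L. ``A proof of the Bieberbach conjecture.''
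{\em Acta Math.} {\bf 154} (1985) 137--152.

\bibitem[D]{D} Duren, P.L. {\em Univalent Functions}, New York,
Springer-Verlag 1983.

\bibitem[EV]{EV} Efraimidis, I. and Vukoti\'c, D. ``Applications of
Livingston-type inequalities to the generalized Zalcman functional.''
{\em Math. Nachr.} {\bf 291} (2018) 1502--1513.

\bibitem[FP]{FP} FitzGerald, C.H. and Pommerenke, Ch. ``The de Branges
theorem on univalent functions.'' {\em Trans. Amer. Math. Soc.} {\bf 290}
(1985) 683--690.

\bibitem[K1]{K1} Krushkal, S.L. ``Univalent functions and holomorphic
motions.'' {\em J. Anal. Math.} {\bf 66} (1995) 253--275.

\bibitem[K2]{K2} Krushkal, S.L. ``Proof of the Zalcman conjecture for initial
coefficients.'' {\em Georgian Math. J.} {\bf 17} (2010) 663--681.

\bibitem[K3]{K3} Krushkal, S.L. ``On Zalcman's and Bieberbach conjectures.''
Preprint, arXiv:2601.10584 (2026).

\bibitem[L]{L} L\"owner, K. ``Untersuchungen \"uber schlichte konforme
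Abbildungen des Einheitskreises. I.'' {\em Math. Ann.} {\bf 89} (1923)
103--121.

\bibitem[M1]{M1} Ma, W. ``The Zalcman conjecture for close-to-convex
functions.'' {\em Proc. Amer. Math. Soc.} {\bf 104} (1988) 741--744.

\bibitem[M2]{M2} Ma, W. ``Generalized Zalcman conjecture for starlike and
typically real functions.'' {\em J. Math. Anal. Appl.} {\bf 234} (1999)
328--339.

\bibitem[O]{O} Osserman, R. ``A sharp Schwarz inequality on the boundary.''
{\em Proc. Amer. Math. Soc.} {\bf 128} (2000) 3513--3517.

\bibitem[We]{We} Weinstein, L. ``The Bieberbach conjecture.'' {\em Internat.
Math. Res. Notices} (1991), no.~5, 61--64.

\bibitem[Wi]{Wi} Wilf, H.S. ``A footnote on two proofs of the
Bieberbach--de Branges theorem.'' {\em Bull. London Math. Soc.} {\bf 26}
(1994) 61--63.

\end{thebibliography}
\end{document}
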